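\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{statement}{Theorem}
\renewcommand{\thestatement}{\Alph{statement}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{Prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\F{\mathbb F}
\def\xx{\mathbf x}\def\ZZ{\mathcal Z}\def\MM{\mathcal M}
\def\al{\alpha}\def\be{\beta}\def\ga{\gamma}\def\de{\delta}
\def\lam{\lambda}\def\si{\sigma}\def\ve{\varepsilon}\def\vt{\vartheta}
\def\la{\langle}\def\ra{\rangle}
\def\Pf{\mathring\Phi}\def\CG{\mathrm{CG}}
\DeclareMathOperator*{\Res}{Res}
\DeclareMathOperator{\Eul}{Eul}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dg}{dg}
\DeclareMathOperator{\Li}{Li}

\begin{document}
\title[Affine multiple Dirichlet series are Jacobi forms]{Affine quadratic Weyl group multiple Dirichlet series are Jacobi forms}
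\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We evaluate in closed form the quadratic Weyl group multiple Dirichlet series of the projective line, for every simply-laced affine root system. The answer is a finite sum of theta quotients, indexed by the maximal sets of orthogonal roots in the underlying finite root system. It follows that the series is a meromorphic Jacobi form of weight zero, with the size of the constant field entering as an elliptic variable. In type $D_4^{(1)}$ we obtain a modular generating function for the weighted fourth moment of quadratic $L$-functions. For $q>1312$, we deduce that this moment is exactly the sum of a convergent series formed by its main term and all its secondary terms.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{}
A quadratic Weyl group multiple Dirichlet series (WMDS) is a generating series for products of quadratic residue symbols, one for each edge of a Dynkin diagram. The star with $k$ legs governs the $k$-th moment of quadratic $L$-functions. For a finite root system, the series over $\F_q(T)$ is a rational function, given by the Weyl group average of Chinta and Gunnells \cite{CG}.

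The fourth moment leads to the affine diagram $D_4^{(1)}$, first studied by Bucur and Diaconu \cite{BD}. Here the functional equations determine the series only up to a function of one variable. A canonical choice is singled out by the axioms of Diaconu and Pa\c sol \cite{DP}; see also \cite{Wh,Sa,SW}. Whitehead \cite{Wh} computed a multiple residue of the canonical series in type $A_r^{(1)}$, $r$ odd. In type $D_4^{(1)}$, Diaconu, Pa\c sol and Popa \cite{DPP} expressed the series as an explicit multiple of the infinite Chinta-Gunnells average, and found a functional equation that does not come from the Weyl group. Diaconu, Ion, Pa\c sol and Popa \cite{DIPP} then proved a residue formula for finite root systems. They predicted an affine analogue, and asked whether the affine series can be written as a sum over a \emph{finite} Weyl group. Closed formulas are known in the degenerate type $A_1^{(1)}$, by work of Popa and Walsh \cite{PW}.

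We show that there is a finite closed formula in every simply-laced affine type, once the place at infinity is included in the series. The formula reveals a new group of symmetries: the series is modular.

\subsection{}\label{sec-def}
Let $\Phi$ be the set of real roots of an affine root system of type $X_r^{(1)}$, with $X=A$, $D$ or $E$. Let $\al_0,\dots,\al_r$ be the simple roots, $Q$ the root lattice, $W$ the Weyl group, and $\de$ the minimal positive imaginary root. The invariant form is scaled so that $\la\al,\al\ra=2$ on $\Phi$. The roots $\al_1,\dots,\al_r$ generate a finite root system $\Pf$, of Coxeter number $h$. We write $\xx^\lam$ for the monomial attached to $\lam\in Q$, and put
\[
x_i=\xx^{\al_i},\qquad t=\xx^\de,\qquad \Delta_\Phi=\prod_{\al\in\Phi^+}(1-\xx^{2\al}).
\]

Throughout, $q\equiv1\pmod 4$ is a prime power. Given a series $f=\sum a_\lam(u)\xx^\lam$ with constant term $1$, the multiple Dirichlet series over $\F_q[T]$ with $p$-part $f$ is
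\begin{equation}\label{eq-Eul}
\Eul(f)=\sum_{(\lam_p)}\ \prod_p a_{\lam_p}(|p|^{-1/2})\,\xx^{(\deg p)\lam_p}\prod_{\{p,p'\}}\Big(\frac p{p'}\Big)^{\la\lam_p,\lam_{p'}\ra}.
\end{equation}
Here $p\ne p'$ run over the monic irreducible polynomials, $\lam_p=0$ for almost all $p$, and $x_i$ stands for $q^{-s_i}$. The canonical series is characterized as follows.

\begin{Prop}\label{prop-can}
Let $r\ge2$. There is a unique series $Z_\Phi(\xx;u)\in\Q[u][[\xx]]$ with constant term $1$ which is invariant under the Chinta-Gunnells action, is congruent to $1+u\sum_ix_i$ modulo $u^2$, and satisfies, for every $q$,
\begin{equation}\label{eq-ltg}
\Eul(Z_\Phi)=Z_\Phi(\xx;q^{1/2}).
\end{equation}
\end{Prop}

The last two conditions are the dominance and local-to-global axioms of \cite{DP,Wh}, in the normalization of \cite{DIPP}. The existence of such a series is not new in the cases treated there, but we include a proof. For $r=1$ we set $Z_\Phi=\prod_{\al\in\Phi^+}(1-u\xx^\al)^{-1}$.

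For $\mu\in Q$, let $\ve^\mu$ be the sign change $\xx^\lam\mapsto(-1)^{\la\lam,\mu\ra}\xx^\lam$. These form a finite group, and we denote by $[f]$ the average of $f$ over it. Our object of study is
\begin{equation}\label{eq-complete}
\ZZ_\Phi(\xx;u)=\big[\,Z_\Phi(\xx;u)\,Z_\Phi(\xx;1/u)\,\big].
\end{equation}
For $u=q^{-1/2}$ this is the WMDS of $\mathbb P^1_{\F_q}$. Indeed, the second factor is the contribution of the finite places, by \eqref{eq-ltg}, and the first is the $p$-part at infinity. The average retains the tuples of divisors $(D_i)$ for which $\sum_j\la\al_i,\al_j\ra D_j$ has even degree for every $i$, as the conductor of a quadratic character must.

\subsection{}\label{sec-main}
A \emph{frame} is a maximal set $B=\{\be_1,\dots,\be_m\}$ of pairwise orthogonal roots in $\Pf$. Call $\al\in\Pf$ \emph{$B$-negative} if the first nonzero number among $\la\al,\be_1\ra,\dots,\la\al,\be_m\ra$ is negative. Let $\sgn(B)=(-1)^k$, where $k$ is the number of $B$-negative roots in $\Pf^+$. This sign does not depend on the ordering of $B$ (Lemma~\ref{lem-frames}).

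Table~\ref{table} gives the type of the subsystem of $\Pf$ orthogonal to a root (see \cite[\S5]{DIPP}), the size $m$ of a frame, and an integer $\nu$. The conventions are $A_{-1}=A_0=\emptyset$, $D_2=A_1\times A_1$ and $D_3=A_3$.

\begin{table}[ht]
\renewcommand{\arraystretch}{1.2}
\begin{tabular}{c|ccccc}
$\Pf$&$A_r$&$D_r$&$E_6$&$E_7$&$E_8$\\\hline
orthogonal to a root&$A_{r-2}$&$D_{r-2}\times A_1$&$A_5$&$D_6$&$E_7$\\
$m$&$\lfloor (r+1)/2\rfloor$&$2\lfloor r/2\rfloor$&$4$&$7$&$8$\\
$\nu$&$\lfloor r/2\rfloor$&$\lfloor (r-1)/2\rfloor$&$3$&$3$&$4$
\end{tabular}
\vspace{1em}
\caption{Orthogonal subsystems and the integers $m$, $\nu$.}\label{table}
\end{table}

Write $(a;b)=\prod_{k\ge0}(1-ab^k)$ and $\theta(x)=(x;t)(t/x;t)$. If $h$ is even, put
\begin{equation}\label{eq-phi}
\phi(x)=\frac{\theta(x)\theta(-x)}{\theta(ux)\theta(x/u)},\qquad K=(t;t^2)^2\,(u^2t;t^2)\,(u^{-2}t;t^2).
\end{equation}
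If $h$ is odd, that is, in type $A_r^{(1)}$ with $r$ even, put instead
\begin{equation}\label{eq-phiodd}
\phi(x)=1-x\frac{d}{dx}\log\big(\theta(ux)\theta(x/u)\big),\qquad K=-(t^2;t^2)^{-2}.
\end{equation}

\begin{statement}\label{thmA}
For every simply-laced affine root system $\Phi$, and $|t|<1$, we have
\begin{equation}\label{eqA}
\ZZ_\Phi(\xx;u)=\frac{K^\nu}{\Delta_\Phi}\bigg[\sum_{B}\sgn(B)\prod_{\be\in B}\phi(\xx^\be)\bigg],
\end{equation}
where $B$ runs over the frames contained in $\Pf^+$.
\end{statement}

The sum is a Pfaffian in type $A$, and it has $2025$ terms in type $E_8$. In type $D_4^{(1)}$, with the outer nodes labelled $1,\dots,4$ and the central node labelled $5$, it is
\begin{equation}\label{eq-D4}
\prod_{j=1}^4\phi(x_j)-\prod_{j=1}^4\phi(x_jx_5)+\phi(x_5)\prod_{j=2}^4\phi(x_1x_jx_5).
\end{equation}
Frames form a single orbit under the Weyl group of $\Pf$, so Theorem~\ref{thmA} answers the question of \cite{DIPP} for the series \eqref{eq-complete}. Setting $x_0=0$ gives the same identity for the Chinta-Gunnells average of $\Pf$, with $K=(-1)^h$ and $\phi(x)=(1-x^2)/((1-ux)(1-x/u))$.

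\subsection{}
Let $e(y)=e^{2\pi iy}$, and write $t=e(\tau)$, $u=e(v)$, and $\xx^\be=e(\la\be,z\ra)$ for $\be\in\Pf$. With $2\rho$ the sum of the roots in $\Pf^+$, put
\[
\widehat\ZZ_\Phi(z,v;\tau)=t^{-(|\Pf^+|+\nu)/6}\,\xx^{2\rho}\,\ZZ_\Phi(\xx;u).
\]
Let $\iota=m-\nu$ if $h$ is even, and $\iota=0$ if $h$ is odd.

\begin{statement}\label{thmB}
The function $\widehat\ZZ_\Phi$ is a meromorphic Jacobi form of weight $0$. For $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in a congruence subgroup of $\mathrm{SL}_2(\Z)$, we have
\begin{equation}\label{eq-mod}
\widehat\ZZ_\Phi\Big(\frac z{c\tau+d},\frac v{c\tau+d};\frac{a\tau+b}{c\tau+d}\Big)=e\Big(-\frac{c\,(h\la z,z\ra+\iota v^2)}{c\tau+d}\Big)\widehat\ZZ_\Phi(z,v;\tau).
\end{equation}
The elliptic law in $v$ is
\begin{equation}\label{eq-extra}
\ZZ_\Phi(\xx;ut)=(-1)^{(h+1)\nu}(u^2t)^{\iota}\,\ZZ_\Phi(\xx;u).
\end{equation}
\end{statement}

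The elliptic law in $z$ consists of the functional equations attached to the translations in $W$. The substitution $u\mapsto ut$ is the one in the extra functional equation of \cite{DPP}, which is a $3\times3$ matrix identity for $Z_\Phi$ in type $D_4^{(1)}$. Equation \eqref{eq-extra} is a scalar counterpart on $\mathbb P^1$, valid in all types. To our knowledge, \eqref{eq-mod} had not been observed or conjectured.

\subsection{}\label{sec-moment}
Let $\Phi$ be of type $D_4^{(1)}$ and $u=q^{-1/2}$. The series $\ZZ_\Phi$ is a sum over the effective divisors $D$ of even degree $2n$ on $\mathbb P^1$, placed at the central node. Write the contribution of $D$ at $x_1=\dots=x_4=1$ as $\mathcal L(D)\,q^{-n}t^n$. If $D$ is reduced, then
\begin{equation}\label{eq-LD}
\mathcal L(D)=\frac12\sum_{\chi}L(\tfrac12,\chi)^4,
\end{equation}
where $\chi$ runs over the two real characters of conductor $D$. Non-reduced divisors carry the usual weights, prescribed by the $p$-part. The weighted fourth moment in genus $n-1$, and its generating function, are
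\[
M_n=\sum_{\deg D=2n}\mathcal L(D),\qquad \MM(t)=\sum_{n\ge0}q^{-n}M_nt^n.
\]
With $\Li_{-3}(y)=y(1+4y+y^2)/(1-y)^4$, put
\[
\Lambda_\pm=\sum_{k\ge1\text{ odd}}\Big(\Li_{-3}(\pm ut^{k/2})+\Li_{-3}(\pm t^{k/2}/u)-16\Li_{-3}(t^k)\Big).
\]

\begin{statement}\label{thmC}
With $K$ as in \eqref{eq-phi}, we have
\begin{equation}\label{eqC}
\MM(t)=\frac K2\sum_\pm\bigg(\frac{u^4}{(t;t^2)^{16}\,\theta(\pm u)^8}+\frac{\Lambda_\pm}{16\,(t;t)^8\,\theta(\pm u\sqrt t\,)^8}\bigg).
\end{equation}
There are quasi-polynomials $Q_k(n)$ of period $k$, of degree at most $10$ for $k$ odd and at most $7$ for $k$ even, with the following properties. Let $n\ge1$ and $X=q^{2n}$.
\begin{enumerate}
\item For every $q$ there is a constant $C_q$ such that
\[
M_n=\sum_{k\le\sqrt n}Q_k(n)X^{\frac12+\frac1{2k}}+O_q\big(X^{\frac12}e^{C_q\sqrt{\log X}}\big).
\]
\item If $q>1312$, then
\[
M_n=\sum_{k=1}^\infty Q_k(n)X^{\frac12+\frac1{2k}},
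\]
and the series converges absolutely.
\end{enumerate}
\end{statement}

Secondary terms of this shape were predicted by Diaconu and Twiss \cite{DT}. For the weighted moment over monic polynomials, any fixed number of them is obtained in \cite{DPP}. The closed formula lets us control all of them at once.

\subsection{}
Theorem~\ref{thmA} is proved by induction on the rank. After multiplication by $\Delta_\Phi$, both sides of \eqref{eqA} are elliptic in $z$ and alternating under $W$, so it suffices to compare their residues along one divisor. The necessary input is the affine form of \cite[Theorem A]{DIPP}, with its exact imaginary factor.

Let $\Psi_i$ be the set of roots in $\Phi$ orthogonal to $\al_i$. It is an orthogonal union of affine root systems, all with minimal imaginary root $\de$. Let $Z_{\Psi_i}$ be the product of their canonical series, formed with the positive roots $\Psi_i\cap\Phi^+$ and regarded as a series in $\xx$. We write $\Res_{x_i=1/u}f$ for the value of $(1-ux_i)f$ at $x_i=1/u$.

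\begin{statement}\label{thmD}
For $r\ge2$ and every node $i$,
\[
\Res_{x_i=1/u}Z_\Phi=\frac{Z_{\Psi_i}}{(t^2;t^2)(u^2t^2;t^2)}\prod_{\substack{\al\in\Phi^+\\\la\al,\al_i\ra=1}}\frac1{1-u^2\xx^{2\al}}\ \Bigg|_{x_i=1/u}.
\]
\end{statement}

In type $D_4^{(1)}$ this is \cite[Theorem 1.2]{DPP}, where it is deduced from the extra functional equation. We proceed in the opposite order. As in \cite{DIPP}, the point is that the residue has the functional equations of $\Psi_i$. We reduce this to one computation in type $A_2$, using the factorization of Weyl group elements due to Deodhar and Brink--Howlett \cite{De,BH}.

\subsection{}
Theorem~\ref{thmA} is akin to Macdonald's identities \cite{Mac} and to the Kac--Wakimoto identities \cite{KW}. Comparing residues of elliptic functions is a classical way to prove such formulas; for elliptic Pfaffians in this context, see \cite{Za,Ro}. Sums over maximal sets of orthogonal roots, generalizing sums over perfect matchings, were studied by Green and Xu \cite{GX}.

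Our results concern the projective line and the weighted moment. We do not sieve to reduced divisors; for the unweighted moment see \cite{Fl} and, for large $q$, \cite{BDPW,MPPR}. We prove nothing over number fields, and we do not obtain the matrix form of the extra functional equation for $Z_\Phi$.

\section{The Chinta-Gunnells action}

\subsection{}
The group $W$ acts by $w\xx^\lam=\xx^{w\lam}$. It is generated by the Weyl group of $\Pf$ and the translations $\lam\mapsto\lam+\la\lam,\mu\ra\de$, $\mu\in\Z\Pf$. For $\al\in\Phi$, let $\si_\al$ be the corresponding reflection, and let $f^\pm_\al=\frac12(f\pm\ve^\al f)$. For $\al=\al_i$ we write $\si_i$ and $f_i^\pm$. The Chinta-Gunnells functional equation at $\al$ is
\begin{equation}\label{eq-FE}
f=\frac{1-u\xx^{-\al}}{1-u\xx^\al}\,\si_\al f_\al^++\xx^{-\al}\,\si_\al f^-_\al .
\end{equation}
For a formal series $f=\sum a_\lam\xx^\lam$, we interpret it as the system
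\begin{equation}\label{eq-rec}
\begin{aligned}
a_\lam-ua_{\lam-\al}&=a_{\si_\al\lam}-ua_{\si_\al\lam-\al}&&\text{if $\la\lam,\al\ra$ is even},\\
a_\lam&=a_{\si_\al\lam-\al}&&\text{if $\la\lam,\al\ra$ is odd}.
\end{aligned}
\end{equation}
A series is \emph{invariant} if it satisfies \eqref{eq-rec} at every simple root.

For a power series and $\al=\al_i$, the system \eqref{eq-rec} has the following equivalent form. Whenever $\xx^\lam$ is a monomial in the variables $x_j$, $j\ne i$, and $e=-\la\lam,\al_i\ra$, we have
\begin{equation}\label{eq-string}
\sum_{k\ge0}a_{\lam+k\al_i}x^k=\begin{cases}g(x)/(1-ux)&\text{if $e$ is even},\\ g(x)&\text{if $e$ is odd},\end{cases}
\end{equation}
for a polynomial $g$ such that $g(x)=x^{2\lfloor e/2\rfloor}g(1/x)$.

\subsection{}
Let $\dg(f)=\sum_ka_{k\de}t^k$ be the diagonal part of $f$. The next lemma is a variant of the uniqueness statement in \cite{BD,Wh}.

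\begin{lemma}\label{lem-unique}
Let $\Psi$ be $\Phi$ or one of the $\Psi_i$. Let $\ell\colon Q\to\Z$ be linear and positive on the simple roots of $\Psi$. Let $f$ be a series supported in $\Q\Psi+\Q\de$, with $\ell$ bounded below on its support. If $f$ satisfies \eqref{eq-rec} at the simple roots of $\Psi$ and $\dg(f)=0$, then $f=0$.
\end{lemma}

\begin{proof}
Otherwise, choose $\lam$ in the support with $\ell(\lam)$ minimal. Since $\lam\notin\Z\de$, it is not orthogonal to $\Psi$. In each component of $\Psi$, $\de$ is a combination of all the simple roots with positive coefficients. Hence $\la\lam,\al\ra>0$ for some simple root $\al$ of $\Psi$. Now \eqref{eq-rec} expresses $a_\lam$ through coefficients with smaller $\ell$, so $a_\lam=0$, a contradiction.
\end{proof}

\subsection{}
From now on $r\ge2$, unless stated otherwise. Put $D_\Phi=\prod_{\al\in\Phi^+}(1-u^2\xx^{2\al})$. Given adjacent nodes $i,k$, a \emph{slice} of a series is the sum of its terms with prescribed exponents of all $x_j$, $j\ne i,k$.

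\begin{Prop}\label{prop-CG}
There is an invariant series $Z^\CG\in\Q[u][[\xx]]$ with constant term $1$, such that $D_\Phi Z^\CG$ is holomorphic for $\xx\in\C^{r+1}$, $|t|<1$, $u\in\C$. Each of its slices is a polynomial divided by
\begin{equation}\label{eq-den}
(1-u^2x_i^2)(1-u^2x_k^2)(1-u^2x_i^2x_k^2).
\end{equation}
\end{Prop}

\begin{proof}
The first assertion is known (\cite[Proposition 3.1]{DPP}, \cite{PW}), and we recall the argument. Let $f|\si_j$ be $-x_j^2$ times the right-hand side of \eqref{eq-FE} for $\al=\al_j$. By \cite{CG} these operators satisfy the Coxeter relations, so they define an action of $W$. Put $S=\sum_w1|w$ and $Z^\CG=S/\Delta_\Phi$.

If $w$ has length $l$, then $1|w$ is a signed sum of $2^l$ products $\prod_\be J(\pm\xx^\be)$. Here $\be$ runs over the $l$ inversions of $w$, and $J(x)=\frac x2\big(\frac{x-u}{1-ux}\pm1\big)$. The sum of the heights of $l$ distinct positive roots is $\gg l^2$. Hence $D_\Phi S$ converges normally in the stated region. The relation $S=S|\si_j$ forces $S$ to vanish on $x_j=\pm1$, and then, by invariance, on every $\xx^\al=\pm1$. So $D_\Phi Z^\CG$ is holomorphic, and $Z^\CG$ satisfies \eqref{eq-FE} at the simple roots. As a function of one variable $x_j$, each coefficient of $Z^\CG$ is rational with poles only at $\pm1/u$, so \eqref{eq-FE} gives \eqref{eq-string}.

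Only three positive roots are supported on $\{i,k\}$, so only finitely many $w$ contribute to a given slice. The slices of $D_\Phi Z^\CG$ are therefore rational and entire, hence polynomial. The quotient of $D_\Phi$ by \eqref{eq-den} has an inverse with polynomial slices, which proves the last assertion.
\end{proof}

By Lemma~\ref{lem-unique}, every invariant power series is $Z^\CG$ times a series in $t$.

\section{The residue and the orthogonal root system}

\subsection{}
Let $Z\in\Q[u][[\xx]]$ be invariant, and put
\[
L_i=\{\lam\in Q:\la\lam,\al_i\ra=0\},\qquad \Pi_i^\pm=\prod_{\substack{\al\in\Phi^+\\\la\al,\al_i\ra=\pm1}}(1-\xx^{2\al}).
\]
If $\la\lam,\al_i\ra=2k$, then $\xx^\lam=x_i^k\,\xx^{\lam-k\al_i}$ with $\lam-k\al_i\in L_i$. When we specialize $x_i$ in a series fixed by $\ve^{\al_i}$, we always use this rule to write the result as a series supported on $L_i$. Define
\begin{equation}\label{eq-R}
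R_i=R_i(Z)=(1-ux_i)\,\Pi_i^+Z_i^+\big|_{x_i=u}.
\end{equation}
By \eqref{eq-string}, its coefficients lie in $\Q[u^{\pm1}]$.

Again by \eqref{eq-string}, $Z$ has no pole at $x_i=-1/u$, and $Z_i^-$ has none at $x_i=1/u$. Since $\si_i$ fixes $(1-ux_i)Z_i^+$ and $L_i$, and interchanges $\Pi_i^+$ and $\Pi_i^-$, we have
\begin{equation}\label{eq-RRes}
\Res_{x_i=1/u}Z=\frac{R_i}{\Pi_i^-}\Big|_{x_i=1/u}=R_i\prod_{\substack{\al\in\Phi^+\\\la\al,\al_i\ra=1}}(1-u\xx^{2\al-\al_i})^{-1}=(1-ux_i)Z_i^+\big|_{x_i=u}.
\end{equation}

\subsection{}
We consider two kinds of \emph{moves} at the node $i$. If $k\ne i$ is not adjacent to $i$, the \emph{orthogonal move} $\si_k$ fixes $\al_i$. If $k$ is adjacent to $i$, the \emph{edge move} $\si_i\si_k$ sends $\al_i$ to $\al_k$. The inversions of the edge move are $\al_k$ and $\al_i+\al_k$, so it maps $\Psi_i^+$ onto $\Psi_k^+$.

\begin{lemma}\label{lem-edge}
Let $k\ne i$. If $k$ is not adjacent to $i$, then $R_i$ satisfies \eqref{eq-rec} at $\al_k$. If $k$ is adjacent to $i$, then $\si_i\si_kR_i=R_k$, coefficient by coefficient.
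\end{lemma}

\begin{proof}
In the first case, $x_i$ and $\Pi_i^+$ are fixed by $\si_k$ and $\ve^{\al_k}$, and each operation in \eqref{eq-R} preserves \eqref{eq-rec} at $\al_k$.

In the second case we may assume $Z=Z^\CG$. Let $w=\si_i\si_k$ and let $f$ be a slice of $Z$. It is a rational function satisfying \eqref{eq-FE} at $\al_i$ and $\al_k$. For $a,b\in\{0,1\}$, let $f^{ab}$ be the part of $f$ on which $\ve^{\al_i}$ and $\ve^{\al_k}$ act by $(-1)^a$ and $(-1)^b$. The even and odd parts of $(1-u/x)/(1-ux)$ are
\[
\ga_0(x)=\frac{1-u^2}{1-u^2x^2},\qquad\ga_1(x)=\frac{u(x-x^{-1})}{1-u^2x^2}.
\]
Apply the functional equation at $\al_i$ and then the one at $\al_k$. With $x=x_i$ and $y=x_ix_k$, we get
\begin{align*}
f^{00}&=\ga_0(x)\big(\ga_0(y)\,wf^{00}+\ga_1(y)\,wf^{10}\big)+\ga_1(x)y^{-1}\,wf^{01},\\
f^{10}&=x^{-1}\big(\ga_1(y)\,wf^{00}+\ga_0(y)\,wf^{10}\big).
\end{align*}
At $x_k=u$ we have $y=ux$, and direct computation gives
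\[
\ga_0(x)\ga_1(y)+\frac{\ga_0(y)}x=0,\qquad
\ga_0(x)\ga_0(y)+\frac{\ga_1(y)}x=\frac{\ga_1(x)}y=\frac{1-x^{-2}}{1-u^2x^2}.
\]
Adding the two equations, we find $(1-u^2x^2)f_k^+=(1-x^{-2})\,wf_i^+$ at $x_k=u$. Since $w(\al_i+\al_k)=-\al_i$, this says that $wf_{(i)}=f_{(k)}$, where
\[
f_{(j)}=(1-x_i^2x_k^2)f_j^+\big|_{x_j=u}\qquad(j=i,k).
\]

By \eqref{eq-den}, the only possible poles of $f_{(k)}$ are at $x_i^2=u^{-4}$. Likewise those of $f_{(i)}$ are at $x_k^2=u^{-4}$, so those of $wf_{(i)}$ with $x_i\ne0$ are at $x_i^2=u^2$. These sets are disjoint. Therefore $f_{(i)}$ and $f_{(k)}$ are Laurent polynomials, and the identity holds coefficientwise.

Finally, $w$ permutes the positive roots not supported on $\{i,k\}$. So it carries $\Pi_i^+/(1-x_i^2x_k^2)$ to $\Pi_k^+/(1-x_i^2x_k^2)$, factor by factor. Multiplying by these products and summing over the slices finishes the proof.
\end{proof}

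\subsection{}
The following is a special case of the results of \cite{De,BH}.

\begin{lemma}\label{lem-moves}
If $w\al_i$ is a simple root, then $w$ is a composite of moves whose lengths add up to the length of $w$. The first move is made at $i$, and each later one at the node reached by its predecessors.
\end{lemma}

\begin{proof}
If $w\ne1$, choose $k$ with $w\al_k<0$; then $k\ne i$. If $k$ is not adjacent to $i$, pass to $w\si_k$, which is shorter by $1$. Otherwise $w(\al_i+\al_k)$ is a root of height at most $0$, hence negative. So $w\si_k\si_i$ is shorter than $w$ by $2$, and it sends $\al_k$ to a simple root. Conclude by induction on the length.
\end{proof}

\begin{Prop}\label{prop-res}
The series $R_i$ is supported in $\Q\Psi_i+\Q\de$, and it satisfies \eqref{eq-rec} at every simple root of $\Psi_i$.
\end{Prop}

\begin{proof}
Let $w$ fix $\al_i$, and factor it into moves. Suppose an orthogonal move occurs. Let $\si_k$ be the first one, preceded by a composite $w'$ of edge moves from $i$ to $j$. Then $\be'=w'^{-1}\al_k$ lies in $\Psi_i^+$, and $w\be'<0$ because the lengths add up. By Lemma~\ref{lem-edge}, $R_i=w'^{-1}R_j$ satisfies \eqref{eq-rec} at $\be'$.

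Take $w=\si_\be$, with $\be$ a simple root of $\Psi_i$. An orthogonal move must occur, since $w$ does not preserve $\Psi_i^+$. The only root of $\Psi_i^+$ made negative by $w$ is $\be$, so $\be'=\be$. This proves the second assertion.

Now let $w$ be the translation by an element $\mu\in\Z\Pf$ orthogonal to $\al_i$ and $\Psi_i$. It fixes $\Psi_i$ pointwise, so only edge moves occur, and $wR_i=R_i$. The support of $R_i$ is thus stable under $\lam\mapsto\lam\pm\la\lam,\mu\ra\de$. On this support the coefficient of $\al_j$ is nonnegative for $j\ne i$. Hence the support is orthogonal to every such $\mu$, which is the first assertion.
\end{proof}

\section{The canonical series}

\subsection{}
Let $Z^\circ=Z^\CG/\dg(Z^\CG)=\sum a_\lam(u)\xx^\lam$ be the invariant series with diagonal part $1$. We determine its terms of lowest order in $u$. Put $\|\lam\|^2=\frac12\la\lam,\lam\ra$.

\begin{lemma}\label{lem-norm}
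If $u^j$ occurs in $a_\lam$, then $j\ge\|\lam\|$ and $j\equiv\|\lam\|^2\pmod2$.
\end{lemma}

\begin{proof}
This is clear for $\lam\in\Z\de$. Otherwise, choose a simple root $\al$ with $d=\la\lam,\al\ra>0$. We have
\[
\|\lam-\al\|^2=\|\lam\|^2-d+1,\qquad\|\si_\al\lam-\al\|^2=\|\lam\|^2+d+1,
\]
and $\|\lam-\al\|\ge\|\lam\|-1$. The claim follows from \eqref{eq-rec} by induction on the height.
\end{proof}

For $\ga\in\Phi$, let $E_\ga$ be the sum, over $j\ge0$ and $\lam\in j\ga+\Z\de$, of $\xx^\lam$ times the coefficient of $u^j$ in $a_\lam$. It depends only on $\ga$ modulo $\de$. Let $E'_\ga$ be the part of this sum with $j$ even.

\begin{lemma}\label{lem-extreme}
We have $E_{-\al_i}=1/(t^2x_i^{-2};t^2)$, and $Z^\circ\equiv1+u\sum_jx_j$ modulo $u^2$.
\end{lemma}

\begin{proof}
Let $\al$ be simple. We compare coefficients of $u^j$ in \eqref{eq-rec} for $\lam\in j\ga+\Z\de$, discarding the terms that vanish by Lemma~\ref{lem-norm}. If $\la\ga,\al\ra=1$, then $\|\lam\pm\al\|^2=j^2\pm j+1$, and we get
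\begin{equation}\label{eq-E1}
E_\ga=E'_\ga=\si_\al E'_{\si_\al\ga}.
\end{equation}
In particular $E_{-\al_i}=E'_{-\al_i}$, since every node has a neighbor. If $\la\ga,\al\ra=2$, then $\ga\equiv\al$ modulo $\de$, and we get $(1-\xx^\al)E_\al=\si_\al E_{-\al}$. Therefore
\begin{equation}\label{eq-E2}
(1-\xx^{2\al})E'_\al=\si_\al E'_{-\al},\qquad E_\al=(1+\xx^\al)E'_\al .
\end{equation}

Put $\widetilde E_\ga=E'_\ga\prod_\be(1-\xx^{2\be})$, the product being over the positive roots $\be\equiv\ga$ modulo $\de$. By \eqref{eq-E1} and \eqref{eq-E2}, we have $\si_\al\widetilde E_\ga=\widetilde E_{\si_\al\ga}$ when $\la\ga,\al\ra>0$. The same follows for $\la\ga,\al\ra<0$ by symmetry, and it is trivial for $\la\ga,\al\ra=0$. So $\widetilde E_\ga$ is fixed by all translations. Being a power series, it has only terms with $j=0$, and $\widetilde E_\ga=1$. This gives the first assertion.

By Lemma~\ref{lem-norm}, $Z^\circ\equiv1$ modulo $u$, and $u^1$ can occur in $a_\lam$ only if $\lam$ is a root. Every root pairs positively with some simple root. So \eqref{eq-E1} and \eqref{eq-E2} show that $u^1$ occurs only for simple $\lam$, with coefficient $1$.
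\end{proof}

\begin{lemma}\label{lem-diag}
The series $\dg(R_i(Z^\circ))$ lies in $\Q[u^2][[t]]$, and it equals $1/(t^2;t^2)$ at $u=0$.
\end{lemma}

\begin{proof}
At $x_i=u$, a term $u^j\xx^\lam$ of $Z^\circ$ with $\la\lam,\al_i\ra=2k$ becomes $u^{j+k}\xx^{\lam-k\al_i}$. By Cauchy--Schwarz, $|k|\le\|\lam\|\le j$. So $j+k\ge0$, with equality exactly when $\lam\in-j\al_i+\Z\de$. Also $\Pi_i^+$ becomes $\prod(1-u\xx^{2\al-\al_i})$. Hence $R_i$ has polynomial coefficients, and its value at $u=0$ is obtained from $E_{-\al_i}$ by replacing $t^nx_i^{-j}$ with $t^n$. This value is $1/(t^2;t^2)$.

The congruence in Lemma~\ref{lem-norm} survives multiplication by $\Pi_i^+$. It also survives the specialization, because $\|\lam-k\al_i\|^2=\|\lam\|^2-k^2$. So the diagonal terms are even in $u$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop-can} and Theorem~\ref{thmD}}\label{sec-can}
By induction on $r\ge1$, we construct an invariant series $Z_\Phi\in\Q[u][[\xx]]$ with constant term $1$ such that
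\begin{enumerate}
\item[(a)] $\dg(Z_\Phi)\in1+u^2\Q[u^2][[t]]$;
\item[(b)] $D_\Phi Z_\Phi$ is a holomorphic function on $|t|<1$, $u\ne0$, times a meromorphic function of $(t,u)$;
\item[(c)] the identity \eqref{eq-ltg} holds.
\end{enumerate}
We use two rules that follow at once from \eqref{eq-Eul}. First, $\Eul(fg)=\Eul(f)\Eul(g)$ if the supports of $f$ and $g$ pair evenly with each other. Second,
\begin{equation}\label{eq-zeta}
\Eul\big((1-u^a\xx^\lam)^{-1}\big)=(1-q^{1-a/2}\xx^\lam)^{-1}.
\end{equation}
For $r=1$ all pairings are even, so the product in \S\ref{sec-def} has the required properties.

Let $r\ge2$, and put $c^\circ=\dg(R_i(Z^\circ))/\dg(Z_{\Psi_i})$. By Proposition~\ref{prop-res}, we may apply Lemma~\ref{lem-unique} to $R_i(Z^\circ)-c^\circ Z_{\Psi_i}$, taking for $\ell$ the sum of the coefficients of the $\al_j$, $j\ne i$. Thus $R_i(Z^\circ)=c^\circ Z_{\Psi_i}$. By Lemma~\ref{lem-edge}, $c^\circ$ is independent of $i$. Define
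\[
c(u)=\frac1{(t^2;t^2)(u^2t^2;t^2)},\qquad Z_\Phi=\frac{c(u)}{c^\circ}\,Z^\circ .
\]
Then
\begin{equation}\label{eq-Rc}
R_i(Z_\Phi)=c(u)\,Z_{\Psi_i},
\end{equation}
which by \eqref{eq-RRes} is the formula of Theorem~\ref{thmD}. Lemma~\ref{lem-diag} and the induction hypothesis give $c/c^\circ\in1+u^2\Q[u^2][[t]]$. This is (a). By Lemma~\ref{lem-extreme}, it also gives the congruence in Proposition~\ref{prop-can}.

For (b), take $i\ne0$. The series $R_i(Z^\CG)/Z_{\Psi_i}$ depends only on $(t,u)$. It is the expansion of a meromorphic function, by Proposition~\ref{prop-CG} and the induction hypothesis. Letting $x_0$ vary, we see that it is meromorphic for $|t|<1$, $u\ne0$. Since $Z_\Phi/Z^\CG$ is $c(u)$ divided by this series, (b) follows.

For (c), write $\lam_p=\lam_p^0+k_p\al_i$ in \eqref{eq-Eul}, with $\lam_p^0$ not involving $\al_i$. Fix the $\lam_p^0$. Let $e_p=-\la\lam_p^0,\al_i\ra$, and let $d$ be the product of the $p$ with $e_p$ odd. By \eqref{eq-string}, the sum over the $k_p$ equals a signed monomial in the other variables times
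\begin{equation}\label{eq-global}
L(x_i,d)\prod_pg_p(\pm x_i^{\deg p}),\qquad L(x,d)=\sum_{f\text{ monic}}\Big(\frac df\Big)(q^{-1/2}x)^{\deg f}.
\end{equation}
Almost all $g_p$ equal $1$, and all the signs are $+$ if $d=1$. If $\deg d$ is odd, $L(x,d)$ is a self-reciprocal polynomial of degree $\deg d-1$. If $\deg d$ is even, $(1-q^{1/2}x)L(x,d)$ is one of degree $\deg d$. So $\Eul(Z_\Phi)$ satisfies \eqref{eq-string} with $u=q^{1/2}$. By Lemma~\ref{lem-unique}, it is $Z_\Phi(\xx;q^{1/2})$ times a series in $t$.

It remains to compare residues at $x_i=q^{-1/2}$. The residue of \eqref{eq-global} is $\prod_pg_p(|p|^{-1/2})$ if $d=1$, and zero otherwise. Hence, by \eqref{eq-RRes} and \eqref{eq-Rc}, the residue of $\Eul(Z_\Phi)$ is
\[
\Eul\big((1-ux_i)(Z_\Phi)_i^+\big|_{x_i=u}\big)=\Eul\Big(c(u)\,Z_{\Psi_i}\prod_{\substack{\al\in\Phi^+\\\la\al,\al_i\ra=1}}(1-u\xx^{2\al-\al_i})^{-1}\Big).
\]
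The elements $\de$ and $2\al-\al_i$ pair evenly with $L_i$, so $\Eul$ can be applied to each factor separately. In every case its effect is to set $u=q^{1/2}$. For $Z_{\Psi_i}$ this is the induction hypothesis, and for the rest it follows from \eqref{eq-zeta}, which interchanges the two factors of $c(u)$. The result is the residue of $Z_\Phi(\xx;q^{1/2})$, which proves (c).

For uniqueness, two series as in Proposition~\ref{prop-can} have a ratio that is a series in $t$, congruent to $1$ modulo $u^2$. Suppose it is $1+b(u)t^k+\cdots$ with $b\ne0$. Then \eqref{eq-ltg} gives $b(q^{1/2})=q\,b(q^{-1/2})$ for all $q$, so $b(u)=u^2b(1/u)$. This is impossible for a nonzero polynomial divisible by $u^2$. \qed

\section{Sums over frames}

\subsection{}
In this section we fix a node $i\ne0$, and let $\mathring\Psi_i=\Psi_i\cap\Pf$.

\begin{lemma}\label{lem-frames}
Let $B$ be a frame of $\Pf$.
\begin{enumerate}
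\item The sign $\sgn(B)$ is independent of the ordering of $B$, and $\sgn(wB)=\det(w)\sgn(B)$ for $w$ in the Weyl group of $\Pf$.
\item If $B=\{\al_i\}\cup B'$, then $\sgn(B)=(-1)^h\sgn(B')$, the last sign being computed in $\mathring\Psi_i$.
\item If $h$ is even, then $\sum_{\be\in B}\la\al,\be\ra$ is even for every $\al\in\Pf$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) For a given ordering, the $B$-negative roots form a set $w_B\Pf^-$, and $\sgn(B)=\det w_B$. This gives the equivariance. Interchanging $\be_j$ and $\be_{j+1}$ changes the status of precisely the roots $\pm\al$ with
\[
\al\perp\be_1,\dots,\be_{j-1},\qquad\la\al,\be_j\ra=1,\qquad\la\al,\be_{j+1}\ra=-1.
\]
The map $\al\mapsto\be_j-\be_{j+1}-\al$ is an involution on the set of such $\al$. It has no fixed point, since $(\be_j-\be_{j+1})/2$ is not a root. So the set has even cardinality, and the sign is unchanged.

(2) Put $\al_i$ first. The ratio of the two signs is $(-1)^k$, where $k$ counts the $\al\in\Pf^+$ with $\la\al,\al_i\ra=-1$. The identity $\sum_{\al\in\Pf^+}\la\al,z\ra^2=h\la z,z\ra$ at $z=\al_i$ reads $4+2k=2h$.

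(3) By Bessel's inequality, at most four of the $\la\al,\be\ra$ are odd. If exactly three are, then $2\al-\sum_\be\la\al,\be\ra\be$ has square length $2$. It is thus a root orthogonal to $B$, which is impossible. Suppose exactly one is odd, say for $\be_1$. The roots orthogonal to $\be_2,\dots,\be_m$ form a root system that contains $\al$ and has $\{\be_1\}$ as a frame. By Table~\ref{table} it is of type $A_2$. But the table also shows that, when $h$ is even, repeated passage to orthogonal subsystems produces only components of even Coxeter number.
\end{proof}

When $h$ is odd we use the following substitute for (3). The roots are then $e_a-e_b$ with $1\le a,b\le2m+1$, and each frame leaves one index unused.

\begin{lemma}\label{lem-odd}
Let $(y_{ab})$ be a skew-symmetric matrix of size $2m+1$. The sum $\sum_{B\subset\Pf^+}\sgn(B)\prod_{e_a-e_b\in B}y_{ab}$ does not change when $y_{ab}$ is replaced by $y_{ab}+s_a-s_b$.
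\end{lemma}

\begin{proof}
We may assume that a single $s_a$ is nonzero. By Lemma~\ref{lem-frames}(1), a term does not change if one root of its frame is negated. So we may write the root involving $a$, if there is one, as $e_a-e_b$. The term then changes by $s_a\sgn(B)$ times the product of its other factors. Interchanging $b$ with the unused index reverses $\sgn(B)$ and preserves these factors. So the changes cancel in pairs.
\end{proof}

\subsection{}
Let $G_\Phi$ be the sum inside the brackets in \eqref{eqA}. Define $G_{\Psi_i}$ as the product of the corresponding sums over the components of $\Psi_i$. By Table~\ref{table}, these components have the same $\phi$ and $K$ as $\Phi$, and their integers $\nu$ add up to $\nu-1$.

\begin{Prop}\label{prop-G}
We have $wG_\Phi=\det(w)G_\Phi$ for all $w\in W$, and
\[
K\Res_{x_i=1/u}G_\Phi=(t^2;t^2)^{-2}\,G_{\Psi_i}.
\]
\end{Prop}

\begin{proof}
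From $\theta(tx)=\theta(1/x)=-\theta(x)/x$ we get
\[
\phi(1/x)=-\phi(x),\qquad\phi(tx)=\begin{cases}-\phi(x)&\text{if $h$ is even},\\\phi(x)+2&\text{if $h$ is odd}.\end{cases}
\]
The first identity and Lemma~\ref{lem-frames}(1) show that $G_\Phi$ is alternating under the finite Weyl group. The second shows that it is fixed by translations, by Lemma~\ref{lem-frames}(3) or Lemma~\ref{lem-odd}.

Only the frames containing $\al_i$ contribute to the residue. By Lemma~\ref{lem-frames}(2), it equals $(-1)^h\varrho\,G_{\Psi_i}$, where $\varrho$ is the value of $(1-ux)\phi(x)$ at $x=1/u$. If $h$ is odd, then $\varrho=1$. If $h$ is even, then
\[
\varrho=\frac{\theta(1/u)\theta(-1/u)}{(t;t)^2\,\theta(u^{-2})}=\frac1{(t;t)^2(u^2t;t^2)(u^{-2}t;t^2)}.
\]
In both cases $(-1)^hK\varrho=(t^2;t^2)^{-2}$.
\end{proof}

\section{The series of the projective line}

\subsection{}
Put $H_\Phi=\Delta_\Phi\,Z_\Phi(\xx;u)Z_\Phi(\xx;1/u)$, so that $[H_\Phi]=\Delta_\Phi\ZZ_\Phi$. Define $H_{\Psi_i}$ and $\Delta_{\Psi_i}$ as products over components. We first show that $H_\Phi$ has the properties just established for $G_\Phi$.

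\begin{Prop}\label{prop-H}
We have $w[H_\Phi]=\det(w)[H_\Phi]$ for all $w\in W$, and
\[
\Res_{x_i=1/u}(H_\Phi)_i^+=(t^2;t^2)^{-2}\,H_{\Psi_i}.
\]
\end{Prop}

\begin{proof}
Let $f=Z_\Phi(\xx;u)$ and $g=Z_\Phi(\xx;1/u)$. For any node $j$ we have $(fg)_j^+=f_j^+g_j^++f_j^-g_j^-$, and
\[
\frac{1-u/x_j}{1-ux_j}\cdot\frac{1-1/(ux_j)}{1-x_j/u}=\frac1{x_j^2}.
\]
So \eqref{eq-FE} shows that $\si_j$ multiplies both summands by $x_j^2$. It multiplies $\Delta_\Phi$ by $-x_j^{-2}$, and it normalizes the group of sign changes. This proves the first assertion.

At $x_i=1/u$, only $f_i^+g_i^+$ has a pole. We use \eqref{eq-RRes} and \eqref{eq-Rc} for $f$, and \eqref{eq-R} and \eqref{eq-Rc}, with $u$ replaced by $1/u$, for $g$. On $x_i=1/u$ they give
\[
\Res f=\frac{c(u)Z_{\Psi_i}(\xx;u)}{\Pi_i^-},\qquad g_i^+=\frac{c(1/u)Z_{\Psi_i}(\xx;1/u)}{(1-u^{-2})\,\Pi_i^+}.
\]
Sorting the positive roots by their pairing with $\al_i$, we have on the same locus
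\[
\Delta_\Phi=\Delta_{\Psi_i}\,\Pi_i^+\,\Pi_i^-\,(u^{-2};t^2)(u^2t^2;t^2).
\]
The product of these three expressions is $(t^2;t^2)^{-2}H_{\Psi_i}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thmA}}
We show by induction on $r$ that $[J]=0$, where $J=H_\Phi-K^\nu G_\Phi$. For the empty system both terms are $1$. For $r=1$, the definitions give $H_\Phi=\phi(x_1)=G_\Phi$.

Let $r\ge2$. Fix $t$ and $u$ multiplicatively independent, with $0<|t|<1$. We also require that $(t,u^{\pm1})$ avoid the poles of the meromorphic factors in \S\ref{sec-can}(b), for $\Phi$ and for the components of $\Psi_i$. Such pairs are dense, so it is enough to treat them. Regard $J$ as a meromorphic function of $(x_1,\dots,x_r)\in(\C^\times)^r$. Its poles are at most simple, and they lie on the distinct hypersurfaces
\begin{equation}\label{eq-hyp}
\xx^\al=\pm1/u,\qquad\al\in\Phi .
\end{equation}

Neither $H_\Phi$ nor $G_\Phi$ has a pole along $x_i=-1/u$. So the residue of $[J]$ along $x_i=1/u$ is half the average of $\Res J$ over the $\ve^\mu$ with $\la\mu,\al_i\ra$ even. This group contains $\ve^{\al_i}$, and all $\ve^\be$ with $\be\in\Psi_i$. By Propositions~\ref{prop-G} and~\ref{prop-H}, averaging over $\ve^{\al_i}$ gives
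\[
(t^2;t^2)^{-2}\big(H_{\Psi_i}-K^{\nu-1}G_{\Psi_i}\big).
\]
Averaging further over the group generated by the $\ve^\be$ gives zero, by the induction hypothesis for the components of $\Psi_i$. Thus $[J]$ has no pole along $x_i=1/u$.

The function $[J]$ is alternating under $W$ and fixed by the sign changes. Since $r\ge2$, these two groups together permute the hypersurfaces \eqref{eq-hyp} transitively. Hence $[J]$ is holomorphic on $(\C^\times)^r$. It is fixed by the translations, which act with compact quotient, so it is constant. An alternating constant is zero. \qed

\subsection{Proof of Theorem~\ref{thmB}}
If $h$ is even, the substitution $u\mapsto ut$ multiplies $\phi$ by $u^2t$ and $K$ by $-1/(u^2t)$. If $h$ is odd, it fixes both. This gives \eqref{eq-extra}. The function $\Delta_\Phi\ZZ_\Phi$ is elliptic in $z$ by Proposition~\ref{prop-H}.

Let $\vt_1,\dots,\vt_4$ be the Jacobi theta functions with nome $t^{1/2}$, and $\eta$ the Dedekind function. For $x=e(y)$, the triple product formula reads
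\[
(t;t)\,\theta(x)=-ix^{1/2}t^{-1/8}\vt_1(y),\qquad(t;t)\,\theta(-x)=x^{1/2}t^{-1/8}\vt_2(y).
\]
Since $\Delta_\Phi=\prod_{\be\in\Pf^+}\theta(\xx^\be)\theta(-\xx^\be)$, we get
\[
\frac{t^{-|\Pf^+|/6}\,\xx^{2\rho}}{\Delta_\Phi}=\prod_{\be\in\Pf^+}\frac{i\,\eta(\tau)^2}{\vt_1(\la\be,z\ra)\,\vt_2(\la\be,z\ra)}.
\]
On a suitable congruence subgroup, each $\vt_j(y)/\eta(\tau)$ transforms with weight $0$ and index $y^2/2$, and $\eta(\tau)^2$ and $\eta(2\tau)^2$ with weight $1$, all with trivial multiplier. So the product above has weight $0$ and index $-h\la z,z\ra$.

If $h$ is even, then
\[
\phi(x)=\frac{i\,\vt_1(y)\vt_2(y)}{\vt_1(y+v)\vt_1(y-v)},\qquad t^{-1/6}K=\frac{\vt_3(v)\vt_4(v)}{\eta(2\tau)^2}.
\]
Replacing $x$ by $-x$ interchanges $\vt_1$ and $\vt_2$ up to sign. So $\phi(\pm x)$ has weight $0$ and index $-v^2$, while $t^{-1/6}K$ has weight $0$ and index $v^2$. Thus every term of \eqref{eqA} satisfies \eqref{eq-mod}.

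If $h$ is odd, then $t^{-1/6}K=-\eta(2\tau)^{-2}$ has weight $-1$, and $\nu=m$. Also $\phi(\pm x)=-\frac1{2\pi i}\partial_y\log\big(\vt_j(y+v)\vt_j(y-v)\big)$, with $j=1$ or $2$. The modular substitution takes $\phi(\pm x)$ to $(c\tau+d)\phi(\pm x)-2cy$. The terms $2cy$, with $y=\la\be,z\ra$, drop out of the sum over frames by Lemma~\ref{lem-odd}. So this sum has weight $m$ and index $0$, and \eqref{eq-mod} follows. \qed

\section{The fourth moment}

\subsection{}
Let $\Phi$ be of type $D_4^{(1)}$, labelled as in \S\ref{sec-main}, with $4$ as the affine node. By \eqref{eq-string}, the coefficient of each power of $x_5$ in $Z_\Phi$ is a polynomial divided by $\prod_{j\le4}(1-ux_j)$. So the contribution of a divisor $D$ is a rational function of $x_1,\dots,x_4$, regular at $x_j=1$, and $\mathcal L(D)$ is well defined. The coefficients of $x_5^0$ and $x_5^1$ are $\prod_{j\le4}(1-ux_j)^{-1}$ and $u$.

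Let $D$ be reduced of degree $2n$, with finite part given by the monic polynomial $d$. Before averaging, $D$ contributes $q^{-n}x_5^{2n}$ times the product of the four complete $L$-functions $L(\frac12+s_j,\chi_d)$. The sign change $x_j\mapsto-x_j$ ($j\le4$) twists $\chi_d$ by the unramified quadratic character. This gives \eqref{eq-LD}.

\subsection{Proof of \eqref{eqC}}
There are three frames in $\Pf^+$. Since $\phi(t/x)=\phi(x)$, we may replace a root $\be$ by $\de-\be$, and the frames then give the three products in \eqref{eq-D4}. The first and third contain a simple root, so they have sign $+1$ by Lemma~\ref{lem-frames}(2). The second is the image of the first under $\si_5$. The operation $[\,\cdot\,]$ averages each product with the one obtained by negating all four of its arguments.

Fix $t$, and put $x_j=e^{z_j}$ for $j\le4$ and $x_5=\sqrt t\,e^{-(z_1+\dots+z_4)/2}$. As $z\to0$, we have
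\[
\Delta_\Phi\sim16\,z_1z_2z_3z_4\,(t^2;t^2)^8(t;t^2)^{16},\qquad
\prod_{j=1}^4\phi(\pm x_j)\sim z_1z_2z_3z_4\,\frac{16u^4(t^2;t^2)^8}{\theta(\pm u)^8}.
\]
The arguments in the other two products are $\pm\sqrt t\,e^y$, with $y=\frac12(\pm z_1\pm z_2\pm z_3\pm z_4)$. The number of minus signs in $y$ is odd in the second product and even in the third. The sums $\sum y^2$ agree for the two products, while $\sum y^4$ is larger by $12z_1z_2z_3z_4$ for the third.

The function $\log\phi(\pm\sqrt t\,e^y)$ is even in $y$. Its fourth derivative at $0$ is $2\Lambda_\pm$, because $(x\frac d{dx})^4\log(1-x)=-\Li_{-3}(x)$. Also $\phi(\pm\sqrt t\,)=(t;t^2)^2/\theta(\pm u\sqrt t\,)^2$. So the third product minus the second is
\[
z_1z_2z_3z_4\,\frac{\Lambda_\pm\,(t;t^2)^8}{\theta(\pm u\sqrt t\,)^8}+O(|z|^6).
\]
Letting $z_1=\dots=z_4\to0$ in \eqref{eqA}, with $\nu=1$, gives \eqref{eqC}. \qed

\subsection{Proof of the expansions in Theorem~\ref{thmC}}
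By \eqref{eqC}, the poles of $\MM$ in $|t|<1$ are among the points with $t^k=1/q$, $k\ge1$. Their order is at most $8$ for $k$ even. For $k$ odd it is at most $8+4-1=11$, since $K$ vanishes there. Define $Q_k(n)q^{n/k}$ to be minus the sum of the residues, in the usual sense, of $\MM(t)t^{-n-1}$ at the $k$ points with $t^k=1/q$. Then $Q_k$ is a quasi-polynomial of the stated kind, and for $N\ge1$
\begin{equation}\label{eq-Cauchy}
\Big|q^{-n}M_n-\sum_{k\le N}Q_k(n)q^{n/k}\Big|\le q^{n/(N+\frac12)}\max_{|t|=e^{-\epsilon}}|\MM(t)|,\qquad\epsilon=\frac{\log q}{N+\frac12}.
\end{equation}
We estimate the maximum. Implied constants depend only on $q$.

Let $|x|=e^Y$ with $Y$ bounded. In each factor $1-w$ of $\theta(x)$ with $|w|>1$, take out $-w$. The extracted monomials contribute $Y^2/2\epsilon+O(1)$ to $\log|\theta(x)|$. What remains is one factor $1-w$ with $|w|=e^{-|\xi|}$ for each $\xi\in Y+\epsilon\Z$. The integrals of $\log(1+e^{-|\xi|})$ and $\log(1-e^{-|\xi|})$ over $\mathbb R$ are $\pi^2/6$ and $-\pi^2/3$. Therefore
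\begin{equation}\label{eq-theta}
-\frac{\pi^2}{3\epsilon}-O(\log2N)\le\log|\theta(x)|-\frac{Y^2}{2\epsilon}\le\frac{\pi^2}{6\epsilon}+O(1),
\end{equation}
where the lower bound requires $Y$ to be at distance at least $\epsilon/4$ from $\epsilon\Z$.

Put $L=\frac12\log q$, so that $L/\epsilon=N/2+1/4$. Up to factors $(2N)^{O(1)}$, the following bounds hold on $|t|=e^{-\epsilon}$.
\begin{itemize}
\item By \eqref{eq-theta}, $|\theta(\pm u)|$ and $|\theta(\pm u\sqrt t\,)|$ are at least $\exp\big((L^2/2-\pi^2/3)/\epsilon\big)$.
\item By \eqref{eq-theta} in base $t^2$, $|(u^2t;t^2)(u^{-2}t;t^2)|$ is at most $\exp\big((L^2+\pi^2/12)/\epsilon\big)$.
\item Both $|(t;t^2)|$ and $|(t^2;t^2)|$ are at least $\exp(-\pi^2/12\epsilon)$.
\item $|\Lambda_\pm|$ is at most $1$, since the arguments of $\Li_{-3}$ stay at distance $\gg\epsilon$ from $1$.
\end{itemize}
After cancellation of the factor $(t;t^2)^2$ in $K$, each term of \eqref{eqC} has $14$ factors $(t;t^2)$ or $(t^2;t^2)$ in its denominator. The total exponent is thus $(\frac{47}{12}\pi^2-3L^2)/\epsilon$. So the right-hand side of \eqref{eq-Cauchy} is at most
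\[
(2N)^{O(1)}\,e^{\kappa N}\,q^{n/(N+\frac12)},\qquad\kappa=\frac{47\pi^2-9\log^2q}{12\log q}.
\]

Taking $N=\lfloor\sqrt n\rfloor$ and multiplying by $q^n=X^{1/2}$ proves (1). We have $\kappa<0$ as soon as $q>e^{\pi\sqrt{47}/3}=1311.8\ldots$. In that case, for fixed $n$, the remainder decays exponentially in $N$. The same is then true of the terms of the series, which proves (2). \qed

\begin{remark}
By \eqref{eqC}, $\MM(t)\sim768\,(q^{-1};q^{-1})^{-22}(1-qt)^{-11}$ as $t\to1/q$. So the leading term of $Q_1(n)$ is $(q^{-1};q^{-1})^{-22}\,n^{10}/4725$. The constant $1/4725=1/(1!!\,3!!\,5!!\,7!!)$ is the one given by the fourth moment of characteristic polynomials of random symplectic matrices.
\end{remark}

\end{document}
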